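\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}

\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Regular models and component groups\\ in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $C$ be a smooth projective geometrically connected curve over a global field. Let $\fp$ be a finite place with residue field $k_\fp$, and let $\phi$ be the component group at $\fp$ of the N\'eron model of the Jacobian of $C$. Building on a theorem of Raynaud, Bosch and Liu \cite{BL} showed how to obtain the Tamagawa number $|\phi(k_\fp)|$ from the special fibre of a regular model of $C$. But a curve is usually given by an equation, and the regular model has to be found first. For elliptic curves this is done by Tate's algorithm \cite{Ta}. In general, Lipman's theorem \cite{Lip} ensures that normalizing and blowing up will eventually produce one, without saying at what cost.

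We prove that \emph{a regular model of any curve can be computed in polynomial time}. The time is polynomial simultaneously in the degree of the equation, the length of its coefficients and $\log |k_\fp|$. Nothing is assumed about the genus, the singularities of the equation, the residue characteristic or the wildness of the reduction. It follows that $\phi$, the Tamagawa number and the reduction of divisors to $\phi(k_\fp)$ are computable in polynomial time. It also follows that \emph{the singularities of any surface over a finite field can be resolved in polynomial time}. As far as we know, results of this generality in positive or mixed characteristic were available only in dimension one; see Remark \ref{earlier}.

Section \ref{size} shows that a regular model of polynomial size exists (Theorem \ref{bound}). In Section \ref{norm} we compute the normalization of the projective line along one rational function. The main result, Theorem \ref{main}, is proved in Section \ref{walk} by moving from each component of the special fibre to its neighbours. The essential point is that each new component is described by a function whose size is bounded in terms of the original equation alone, so that sizes do not compound from step to step. Section \ref{appl} contains the applications.

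\smallskip
In the whole paper, $\cO$ is $\mathbb Z$ or $\FF_p[t]$, with fraction field $K$. We fix a prime element $\pi$ of $\cO$, write $R=\cO_{(\pi)}$, and let $k$ be the residue field, of characteristic $p$. The input consists of $\pi$ and an irreducible polynomial $f\in\cO[x,y]$, monic and separable of degree $n\ge1$ in $y$, with discriminant $\Delta\in\cO[x]$. Let $F=K(x)[y]/(f)$, and let $X$ be the regular projective curve over $K$ with function field $F$. It need not be smooth or geometrically connected. Polynomials are written densely, and $s$ is the bit length of the input. A quantity is \emph{bounded} if it is at most $s^c$ for an effective absolute constant $c$.

Our algorithms are deterministic except that they factor polynomials over finite fields, which also allows them to construct irreducible polynomials \cite{Sh}. Thus ``polynomial time'' means expected polynomial time, with an output that is always correct. Without random choices, the time is polynomial in $p$ and the length of the input. We use the known polynomial time algorithms for the following tasks.
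\begin{itemize}
\item[(A)] Linear algebra over $K$, $K(x)$ and $k(T)$, and normal forms of matrices over $\cO$, $R$ and $k[T]$. A solvable linear system over $K[x]$ has a solution of polynomial degree (reduce the free unknowns modulo a maximal non-zero minor), so it reduces to a system over $K$.
\item[(B)] Finding the integral closure of $R$ in a finite \'etale $K$-algebra (Zassenhaus' algorithm; see \cite{BuL}, \cite{Ch}).
\item[(C)] Finding the maximal ideals of a finite commutative $k(T)$-algebra \cite{IRS}.
\item[(D)] In a function field of one variable over $k$, finding the constant field, the genus, the divisor of a function, and its order and value at a place (\cite{He}, \cite{Di}).
\end{itemize}

\section{The size of a regular model}\label{size}

A \emph{model} is a normal projective flat $R$-scheme with generic fibre $X$. Its \emph{components} are the irreducible components of its special fibre, with the reduced structure. A component $E$ has a function field $\kappa(E)$, a normalized valuation $\ord_E$ on $F$, and a multiplicity $d_E=\ord_E\pi$. Components of different models are identified if they define the same valuation.

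For non-constant $u\in K(x)$, let $\cX_u$ be the normalization in $F$ of the line $\PP^1_R$ with coordinate $u$. Its components correspond to the extensions to $F$ of the Gauss valuation of $K(u)$. On a model dominating $\cX_x$, a component is \emph{exceptional} if $x$ maps it to a point. An \emph{snc model} is a regular model dominating $\cX_x$ whose components are regular and cross normally. A \emph{node} is a point lying on two components.

We first deal with the generic fibre. Let $A$ be the integral closure of $K[x]$ in $F$, and let $V_m=H^0(X,m\,x^*\infty)$. The next lemma is of a well-known kind; we give a proof which covers imperfect $K$.

\begin{lem}\label{generic}
A $K[x]$-basis of $A$ can be computed in polynomial time, and a basis of $V_m$ in time polynomial in $s$ and $m$.
\end{lem}

\begin{proof}
Put $A_0=K[x,y]/(f)$ and $c=\deg\Delta$. Then $A_0\subset A\subset\Delta^{-1}A_0$, and we may assume $c\ge1$. It suffices to cut out $A/A_0$ in $\Delta^{-1}A_0/A_0$ by $K$-linear equations of bounded size. Let $\varphi\in\Delta^{-1}A_0$.

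Suppose $K$ has characteristic $p\le 2cn^2$, and let $q$ be the least power of $p$ exceeding $nc$. The zeros of $\Delta$ on $X$ have order at most $nc$, so $\varphi\in A$ if and only if $\Delta\varphi^q\in A_0$. This is a linear condition on the $q$-th powers of the coordinates of $\varphi$. It becomes linear in the coordinates when we expand its coefficients in the basis $1,t,\dots,t^{q-1}$ of $K$ over $K^q$ and extract $q$-th roots.

In all other cases the squarefree part $\Delta_0$ of $\Delta$ is separable and $x$ is tamely ramified. Put
\[
\theta=\frac{\Delta_0}{\Delta_0'}\,\frac{d}{dx},\qquad
\Theta=\prod_{e=1}^{n}\ \prod_{j=0}^{ce-1}\Bigl(\theta-\frac je\Bigr).
\]
Over a separable closure of $K$, a zero of $\Delta$ on $X$ has a formal parameter $T$ with $T^e=\Delta_0$ for some $e\le n$, and $\theta T^j=(j/e)T^j$. If $\varphi$ is regular there, $\Theta\varphi$ vanishes to order at least $ce$, so it is divisible by $\Delta$. If $\varphi$ has a pole there, of order $i\le ce$, then $\Theta\varphi$ has a pole too, because $-i/e$ differs in $K$ from all the fractions occurring in $\Theta$. Hence $\varphi\in A$ if and only if $\Theta\varphi$ lies in the localization of $A_0$ at the zeros of $\Delta$. This is a linear condition of bounded size.

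The same method gives the integral closure $\tilde A$ of $K[1/x]$, and $V_m=A\cap x^m\tilde A$.
\end{proof}

\begin{thm}\label{bound}
There are bounded integers $b$ and $N$, computable from $s$ and $n$, and an snc model $\cX$ with the following properties.
\begin{itemize}
\item[\rm(i)] The geometric special fibre has at most $N$ components and at most $N$ nodes.
\item[\rm(ii)] Every component $E$ satisfies $d_E\le b$.
\item[\rm(iii)] If $E$ and $E'$ meet at a node, then $d_E+d_{E'}>b\ge n\gcd(d_E,d_{E'})$.
\end{itemize}
\end{thm}

We prepare the proof with three lemmas on the minimal desingularization $\cZ$ of $\cX_x$. General facts on fibred surfaces are taken from \cite{Li}, Chapters 8 and 9. Let $\omega=\omega_{\cZ/R}$. A \emph{geometric component} is a component of the regular scheme $\cZ\otimes R^{sh}$. For such a component, on $\cZ$ or on any other regular model,
\begin{equation}\label{fibre}
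d_E\,|E^2|=\sum_{E'\ne E}d_{E'}\,E\cdot E'.
\end{equation}

Put $G=(\deg f)^2$, where $\deg f$ is the total degree in $x,y$, and put $M=\omega\otimes x^*\cO(3)$. As $X$ is the normalization of a plane curve, the degree of $M$ on $X$ is at most $\deg f\,(\deg f-3)+3n\le G$. By adjunction, $\omega\cdot E\ge |E^2|-2$ for every geometric component $E$. So $M\cdot E\ge1$ if $E$ is not exceptional. If $E$ is exceptional, then $M\cdot E=\omega\cdot E\ge0$ by minimality, and equality forces $E$ to be a smooth rational curve with $E^2=-2$.

Call $E$ \emph{major} if $M\cdot E>0$. The union of the other geometric components is negative definite. Its connected components therefore have type $A$, $D$ or $E$; we call them \emph{Dynkin configurations}.

\begin{lem}\label{mults}
There are at most $G$ major components and at most $3G$ Dynkin configurations. Every geometric component of $\cZ$ satisfies $d_E\le18G$ and $d_E|E^2|\le36G$.
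\end{lem}

\begin{proof}
Summing over the major components, we have $\sum d_E\le\sum d_E\,M\cdot E\le G$ and $\sum d_E|E^2|\le\sum d_E(M\cdot E+2)\le 3G$. By (\ref{fibre}), the multiplicities of the non-major components which meet a major one add up to at most $3G$. Every Dynkin configuration contains such a component. This gives the first assertion.

In a Dynkin configuration, let $Z=\sum z_EE$ be the highest root, so that $1\le z_E\le 6$ and $Z\cdot E\le0$. Put $D=\sum d_EE$ and $\lambda=\max d_E/z_E$, both over the configuration. Suppose the maximum is attained at a curve $E$ which meets no major component. Then $(\lambda Z-D)\cdot E\le0$. Since $\lambda Z-D$ is effective and does not contain $E$, it contains no neighbour of $E$. So the maximum is attained at these neighbours too. By connectedness it is attained at a curve meeting a major component, whence $\lambda\le3G$ and $d_E\le 18G$.
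\end{proof}

What remains to be bounded is the number of curves in a Dynkin configuration, and here the size of the coefficients of $f$ must enter. By the symmetry between $x$ and $1/x$, it is enough to consider the part $\cZ^\circ$ of $\cZ$ lying over $\Spec R[x]$.

Put $\cY=\mathbb A^1_R$ if $K=\mathbb Q$, and $\cY=\mathbb A^2_{\FF_p}$ if $K=\FF_p(t)$. In the second case we identify $\omega$ with $\Omega^2_{\cZ/\FF_p}$ by exterior multiplication with $dt$. The \emph{Jacobian} of a generically \'etale morphism $\cZ^\circ\to\cY$ is the pull-back of the standard volume form of $\cY$. It is a non-zero section of $\omega$.

\begin{lem}\label{jac}
There is a bounded integer $J\ge1$ such that, for each exceptional component $E$ of $\cZ^\circ$, some generically \'etale morphism $\cZ^\circ\to\cY$ has a Jacobian of order at most $J$ along $E$.
\end{lem}

\begin{proof}
Let the functions $w_i$ consist of $x$, of the basis of Lemma \ref{generic} scaled so as to be integral over $R[x]$, and of $t$ if $K=\FF_p(t)$. They are regular on $\cZ^\circ$. Let $\eta_\nu$ run through the non-zero forms $dw_i$ if $K=\mathbb Q$, and through the non-zero forms $dw_i\wedge dw_j$ otherwise. Each $\eta_\nu$ is a Jacobian. Since $A$ is regular and the prime field is perfect, the $\eta_\nu$ generate $\omega$ on $\Spec A$.

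Write $\eta_\nu=g_\nu\,dx$. The $g_\nu$ have bounded size and generate an invertible fractional ideal of $A$ containing $1$. So there are $g'_\nu\in A$ with
\[
g'_\nu g_\mu\in A\quad\text{for all }\nu,\mu,\qquad \sum_\nu g'_\nu g_\nu=1 .
\]
This is a linear system over $K[x]$ of bounded size, so the $g'_\nu$ may be taken of bounded size. The rational sections $\xi_\nu=g'_\nu/dx$ of $\omega^{-1}$ are regular on $\Spec A$. Along a non-exceptional component the order of $dx$ is the exponent of the different, which is at most the order of $\Delta$. Hence there is a bounded $c\ge1$ such that all the $\pi^c\xi_\nu$ are regular on $\cZ^\circ$ outside the exceptional components.

For $\xi_\nu\ne0$ write $\dv(\pi^c\xi_\nu)=Z+D$ on $\cZ^\circ$, where $Z$ is exceptional and $D\ge0$ has no exceptional component. For every exceptional $E$ we get
\[
Z\cdot E=-\omega\cdot E-D\cdot E\le0 .
\]
By negative definiteness $Z\ge0$. Thus $\ord_E\xi_\nu\ge-18cG$ for all $\nu$. Since $\sum\eta_\nu\xi_\nu=1$, some $\eta_\nu$ has order at most $J=18cG$ along $E$.
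\end{proof}

\begin{lem}\label{dynkin}
A Dynkin configuration contains at most $4J^2+3$ curves.
\end{lem}

\begin{proof}
All its curves, with at most one exception, form a chain $E_1,\dots,E_\ell$. Assume $\ell\ge3$, and put $m=\lceil\ell/2\rceil$ and $E=E_m$. Take the morphism given by Lemma \ref{jac} for $E$, and extend scalars to $R^{sh}$ (on $\mathbb A^2_{\FF_p}$, to $\bar k$). As the target is affine, the configuration maps to a closed point. Let $(O,\fm)$ be the local ring of that point and $\eta$ the Jacobian. We claim that
\begin{equation}\label{skoda}
\ord_EQ\le\mult(Q)\cdot\ord_E\eta\qquad(0\ne Q\in O).
\end{equation}

We argue by induction on $\ord_E\eta$, allowing the target to be replaced by an iterated blow-up. Blow up $\fm$, and put $e=\ord_E\fm\ge1$. The order of the Jacobian drops by $e$ and remains non-negative. If $Q'$ is a local equation of the strict transform of $Q$, then $\ord_EQ=e\mult(Q)+\ord_EQ'$. If the new centre of $\ord_E$ is the generic point of the exceptional line, $Q'$ is a unit there. Otherwise $\mult(Q')\le\mult(Q)$, and the induction hypothesis applies. This proves (\ref{skoda}).

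By (\ref{skoda}), the ideal $\{Q\in O:\ord_EQ>2J^2\}$ lies in $\fm^{2J+1}$. Its colength is thus at least $(2J+1)(J+1)>2J^2+1$. So the filtration of $O$ by $\ord_E$ has a graded piece of dimension at least $2$ over $\bar k$ in some degree $j\le2J^2$. In other words, there are $Q_1,Q_2\in O$ of order $j$ whose quotient is non-constant on $E$. Let $\lambda\in R^{sh}\cap O$ lift the value of this quotient at a general point of $E$, and put $Q=Q_1-\lambda Q_2$. Then $\ord_EQ=j$, and a horizontal component of $\dv Q$ meets $E$.

The function $Q$ is regular near the chain. Put $a_i=\ord_{E_i}Q\ge0$. From $\dv Q\cdot E_i=0$ we obtain $a_{i-1}+a_{i+1}\le2a_i$ for $1<i<\ell$, with strict inequality for $i=m$. So the sequence $(a_i)$ decreases strictly from $a_m$ all the way to one end of the chain. Hence $2J^2\ge a_m\ge m-1$, and $\ell\le4J^2+2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bound}]
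By Lemmas \ref{mults} and \ref{dynkin}, the number $N_0$ of geometric components of $\cZ$ is bounded. Let $\Gamma$ be their sum, and $\delta$ the sum of the $\delta$-invariants of the singular points of $\Gamma$. Then
\[
\delta\le N_0-\chi(\cO_\Gamma)=N_0+\tfrac12(\Gamma^2+\omega\cdot\Gamma)\le N_0+G .
\]

First blow up singular points of the strict transform of $\Gamma$ until it is regular. The multiplicities $m_j\ge2$ of the strict transform at the centres satisfy $\sum m_j(m_j-1)=2\delta$. The new curves cross normally, and their sum meets the strict transform with total multiplicity at most $\sum m_j\le2\delta$.

Next blow up, as long as possible, points where the local intersection number $i$ of the strict transform with the sum of the new curves exceeds $1$. If two new curves pass through the point, $i$ drops by one. If only one does, $i$ is unchanged and two pass through the next point. So this takes at most $4\delta$ blow-ups, each with $m_j=1$.

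In all there are at most $5\delta$ blow-ups, and $\sum m_j^2\le8\delta$. When a new curve is created, it meets the strict transform of a component $E$ of $\Gamma$. By (\ref{fibre}) its multiplicity is at most $d_E(|E^2|+8\delta)\le36G+144G\delta$. The centres can be taken in Galois orbits, so we obtain an snc model $\cX_0$ over $R$. Its multiplicities and its number of geometric components are bounded, and it has at most $7\delta$ geometric nodes.

Let $b$ be $n$ times our bound for the multiplicities of $\cX_0$. Blow up nodes with $d_E+d_{E'}\le b$ until none is left, and call the result $\cX$. Such a blow-up creates a component of multiplicity $d_E+d_{E'}$ and preserves the greatest common divisor at the nodes. This gives (ii) and (iii). The curves created over a geometric node of $\cX_0$ correspond to distinct pairs of positive integers $(i,j)$ with $id_E+jd_{E'}\le b$. There are at most $b^2$ such pairs, which gives (i).
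\end{proof}

From now on $\cX$, $b$ and $N$ are those of Theorem \ref{bound}. Let $v$ be the Gauss valuation on $K[x]$, with $v(\pi)=1$.

\begin{cor}\label{depth}
For every non-zero $h\in K[x]$ and every component $E$ of $\cX$,
\[
\bigl|\,d_E^{-1}\ord_Eh-v(h)\bigr|\le nN\deg h .
\]
\end{cor}

\begin{proof}
Put $\rho_E=d_E^{-1}\ord_Eh$, and let $H$ be the horizontal part of $\dv h$. Both $\dv h$ and $\dv\pi$ have intersection number zero with each component. Hence, for any set $S$ of components,
\[
\sum_{E\in S,\ E'\notin S}d_Ed_{E'}(E\cdot E')(\rho_E-\rho_{E'})=\sum_{E\in S}d_E\,H\cdot E\le n\deg h .
\]
If $S=\{E:\rho_E\ge r\}$, every term on the left is non-negative. So $\rho$ changes by at most $n\deg h$ between components which meet. Every component is joined by fewer than $N$ such steps to a non-exceptional one, on which $\rho=v(h)$.
\end{proof}

\begin{rem}
Lemma \ref{mults} is a quantitative variant of the finiteness argument of Artin and Winters \cite{AW}. Such numerical arguments cannot bound the length of chains of $(-2)$-curves. Inequality (\ref{skoda}) is a form of the familiar bound for the log canonical threshold in terms of the multiplicity.
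\end{rem}

\section{Normalizations of the projective line}\label{norm}

In this section $u\in K(x)$ is a function with $du/dx\ne0$, and running times are measured in terms of $s$ and the sizes of $u$ and of the other data. Put $n_u=[F:K(u)]=n\deg u$. Let $B_u$ be the integral closure of $R[u]$ in $F$, and let
\[
L_m=H^0(X,m\,u^*\infty),\qquad \Lambda_m=L_m\cap B_u=H^0(\cX_u,u^*\cO(m)).
\]
If $Q$ is the denominator of $u$, then $L_m=Q^{-m}V_{m\deg u}$, so $L_m$ is given by Lemma \ref{generic}. The rings $B_u$ will serve as charts, for the following reason.

\begin{lem}\label{zmt}
Let $z$ be a closed point of a model. If $u$ is regular at $z$ and non-constant on each component through $z$, then the local ring at $z$ is a localization of $B_u$.
\end{lem}

\begin{proof}
The local ring is normal, so it contains $B_u$. The resulting birational morphism from a neighbourhood of $z$ to $\Spec B_u$ is quasi-finite at $z$. Apply Zariski's Main Theorem.
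\end{proof}

A normal surface is Cohen--Macaulay, so $\cE=u_*\cO_{\cX_u}$ is a vector bundle of rank $n_u$ on $\PP^1_R$. Write $\cE_k=\bigoplus_i\cO(-a_i)$, and put $a=n_u+G$.

\begin{lem}\label{split}
We have $a_i\ge0$ and $\sum a_i\le a$. Consequently $\Lambda_a$ generates the $R[u]$-module $B_u$, and $\Lambda_m/\pi\Lambda_m=H^0(\cE_k(m))$ for $m\ge a$.
\end{lem}

\begin{proof}
Comparing Euler characteristics gives $\sum a_i=n_u-\chi(\cO_X)\le a$. To see that $a_i\ge0$, we must show that $u^*\cO(-1)$ has no non-zero section on the special fibre of $\cX_u$, which may be non-reduced.

Suppose there is one, and let $\varphi$ denote local lifts of it. Since the fibre has no embedded points, $r=\min_E d_E^{-1}\ord_E\varphi$ is less than $1$ and independent of the lifts. Choose $l>0$ with $lr\in\mathbb Z$. By normality the $\varphi^l/\pi^{lr}$ are regular. Their values at the generic points of the reduced fibre do not depend on the lifts, and are not all zero. So they define a non-zero section of $u^*\cO(-l)$ on the reduced fibre. This is impossible, since $u^*\cO(1)$ is ample.

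For $m\ge a$ the bundle $\cE_k(m)$ is therefore globally generated with vanishing $H^1$. The last assertions follow from base change and Nakayama's lemma.
\end{proof}

The lattices $\Lambda_m$ can be found from a single normalization in dimension one, by a form of Kronecker substitution.

\begin{lem}\label{kron}
A basis of $\Lambda_m$ can be computed in time polynomial in $s$, $m$ and the size of $u$.
\end{lem}

\begin{proof}
Choose a monic $g\in\cO[T]$, irreducible modulo $\pi$, of degree
\[
l=1+\max(n_um,\ \deg\Delta,\ 2\deg u).
\]
Put $R'=R[T]/(g)$ and $K'=K[T]/(g)$. Then $K'$ is a separable field extension of $K$, and $R'$ is the integral closure of $R$ in it. Let $g_1\in K[x]$ be the numerator of $g(u)$. Its roots have degree at least $l$ over $K$, so they are not zeros of $\Delta$ or of $du/dx$. Hence the fibre of $u\colon X\to\PP^1_K$ over the point $g=0$ is the spectrum of
\[
F'=K[x,y]/(f,g_1),
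\]
and $F'$ is \'etale over $K'$.

Let $\varphi\in L_m$ have image $\varphi'\in F'$. The coefficients of the characteristic polynomial of $\varphi$ over $K(u)$ are polynomials in $u$ of degree at most $n_um<l$. Their classes modulo $g$ are the coefficients of the characteristic polynomial of $\varphi'$ over $K'$. Now a polynomial of degree less than $l$ lies in $R[T]$ if and only if its class lies in $R'$. So $\varphi\in B_u$ if and only if $\varphi'$ is integral over $R$. Thus $\Lambda_m$ is the inverse image, under a known linear map, of the integral closure of $R$ in $F'$. We conclude by (A) and (B).
\end{proof}

A component $E$ of $\cX_u$ corresponds to a prime $\fq$ of $B_u$ which is minimal over $\pi$. A place $z$ of $\kappa(E)$ at which $u$ is finite has as its centre a maximal ideal $\fm\supset\fq$. We call a place $z$ \emph{ordinary for $u$} if $u$ is finite at $z$ and
\begin{itemize}
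\item[(a)] $\fq$ is the only prime minimal over $\pi$ which is contained in $\fm$;
\item[(b)] $\fq$ is principal at $\fm$;
\item[(c)] $B_u/\fq$ is regular at $\fm$.
\end{itemize}
Equivalently, both $\cX_u$ and its reduced special fibre are regular at $\fm$.

\begin{prop}\label{chart}
The following can be done in polynomial time.
\begin{itemize}
\item[\rm(i)] Find generators of $B_u$, the components $E$ of $\cX_u$, and their function fields.
\item[\rm(ii)] Find $\gamma\in F$ with $\ord_E\gamma=-1$. Given $\varphi\in F^*$, find $\ord_E\varphi$ and, if this is zero, the residue of $\varphi$ in $\kappa(E)$.
\item[\rm(iii)] List the places of $\kappa(E)$ which are not ordinary for $u$.
\item[\rm(iv)] Decide whether $E$ equals a given component $E'$ of a second model $\cX_{u'}$, and if so identify the two descriptions of its function field.
\end{itemize}
\end{prop}

\begin{proof}
(i) Generators are given by Lemmas \ref{split} and \ref{kron}. The $k[u]$-algebra $\bar B=B_u/\pi B_u$ is the increasing union of the spaces $H_m=H^0(\cE_k(m))$. We know these spaces for $m\ge a$, and for $m<a$ we have $H_m=\{\varphi\in H_a:u^{a-m}\varphi\in H_a\}$. Linear algebra over $k$ now yields a $k[u]$-basis of $\bar B$ adapted to this filtration, and its multiplication table. It also yields the class in $\bar B$ of any given $\varphi\in B_u$, because $\varphi\in\Lambda_m$ for some $m$ polynomial in its size. Apply (C) to $\bar B\otimes k(u)$ and intersect the maximal ideals with $\bar B$. This gives the primes $\fq$ and the fields $\kappa(E)$.

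(ii) Compute generators of the annihilator of $\fq$ in $\bar B$, which is non-zero. Lift the non-zero ones to $\beta_1,\beta_2,\ldots\in B_u$. The fractional ideal $\fq^{-1}=(B_u:\fq)$ is generated by $1$ and the $\beta_i/\pi$. The element $\gamma=\beta_1/\pi$ lies in $\fq^{-1}$ but not in $B_u$. So it has a simple pole along $E$ and no other pole on $\Spec B_u$.

For non-zero $\varphi\in B_u$, the order $\ord_E\varphi$ is thus the largest $j$ with $\gamma^j\varphi\in B_u$. Membership in $B_u$ is tested on the characteristic polynomial over $K(u)$. As $\varphi$ divides its norm, $j$ is at most $n_u$ times the Gauss valuation of that norm, which is polynomial in the size of the data. The residue of $\gamma^j\varphi$ is obtained from (i). An arbitrary $\varphi$ is the quotient of an element of $B_u$ by an element of $R[u]$, read off from its characteristic polynomial.

(iii) Apart from the poles of $u$, the places in question are the zeros of certain non-zero ideals of $B_u/\fq$. For (a) these are the images of the other primes minimal over $\pi$. For (b) it is the image of $\fq\fq^{-1}$. For (c) it is the annihilator of $\Omega^2_{(B_u/\fq)/k}$, a module of finite length whose presentation over $k[u]$ comes from the multiplication table. We have generators for all these ideals, and (D) applies.

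(iv) We have $E=E'$ exactly when $\ord_{E'}u=0$, the residue of $u$ on $E'$ is non-constant, and $\ord_{E'}\gamma<0$. In that case, compute the residues on $E'$ of the generators of $B_u$.
\end{proof}

\section{Construction of a regular model}\label{walk}

\begin{thm}\label{main}
Given $f$ and $\pi$, one can compute in polynomial time a regular model $\cX'$ of $X$ over $R$ whose special fibre has strict normal crossings. The output consists of:
\begin{itemize}
\item[\rm(i)] the components of $\cX'$, each given as a component of some $\cX_u$, with its multiplicity and function field;
\item[\rm(ii)] the nodes, each given as a pair of places together with the identification of their residue fields;
\item[\rm(iii)] generators of finitely many rings $B_u\subset F$, such that the local ring of $\cX'$ at each closed point is a localization of a specified one of them.
\end{itemize}
\end{thm}

The model $\cX'$ will be a contraction of the model $\cX$ of Theorem \ref{bound}. At the outset the algorithm knows only $b$, $N$ and the non-exceptional components of $\cX$. Since the components $E$ of $\cX$ are regular, we identify their closed points with the places of $\kappa(E)$.

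A point or component of $\cX$ is \emph{finite} if it (or its generic point) lies over $\Spec R[x]$. A \emph{coordinate} for a finite component $E$ is a polynomial $u\in K[x]$ with $du/dx\ne0$ such that $E$ is a component of $\cX_u$. For example, $x$ is a coordinate for every non-exceptional component. The model $\cX_u$ usually has further components which do not occur in $\cX$. The next lemma shows that it nevertheless detects the nodes on $E$ that matter.

\begin{lem}\label{ordinary}
Let $u$ be a coordinate for a finite component $E$ of $\cX$, and let $z\in E$ be a finite closed point.
\begin{itemize}
\item[\rm(i)] If $z$ is not a node, it is ordinary for $u$, and $\cO_{\cX,z}$ is a localization of $B_u$.
\item[\rm(ii)] Suppose $z$ is a node and is ordinary for $u$, with centre $\fm$. In the union of the components other than $E$, let $T$ be the connected component containing $z$. Then $T\cap E=\{z\}$, all components of $T$ are exceptional, and $T$ can be blown down to a regular point with local ring $(B_u)_\fm$.
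\end{itemize}
\end{lem}

\begin{proof}
(i) The poles of $u$ are vertical or lie over $x=\infty$, and $\ord_Eu=0$. So $u$ is regular at $z$, and Lemma \ref{zmt} applies.

(ii) Let $\cW$ be an iterated blow-up of $\cX$ which dominates $\cX_u$, and let $\tilde T$ be the fibre of $\cW\to\cX_u$ over $\fm$. It is connected, and by (c) it meets $E$ only at $z$. By (a), every component of $\cW$ other than $E$ which meets $\tilde T$ is contained in $\tilde T$. There is such a component through $z$, because $z$ is a node of $\cX$. So $\tilde T$ is the connected component containing $z$ of the union of the components of $\cW$ other than $E$.

The fibres of $\cW\to\cX$ are connected, so the inverse image of $T$ has the same description. It therefore equals $\tilde T$, and $T\cap E=\{z\}$.

The function $x$ is integral over $K[u]$ and $\ord_Ex\ge0$. By (a) and normality, $x\in(B_u)_\fm$. So $x$ maps $T$ to a point.

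Finally, $(B_u)_\fm$ is regular, so $\cW\to\cX_u$ is a sequence of blow-ups of points above $\fm$. By Castelnuovo's criterion we can undo these blow-ups on $\cW$. The remaining exceptional curves of $\cW\to\cX$ are disjoint from $\tilde T$. Contracting them as well gives the required blow-down of $\cX$.
\end{proof}

We now show how to pass through a node.

\begin{lem}\label{cross}
Suppose we are given a finite component $E$ of $\cX$ by means of a coordinate, and a finite point $z\in E$ which is a node. Let $E'$ be the other component through $z$. In polynomial time one can find $E'$ with a coordinate $u'$, a function $w\in K(x)$ such that $\cO_{\cX,z}$ is a localization of $B_w$, and the place $z$ of $\kappa(E')$. The sizes of $u'$ and $w$ are bounded in terms of $s$ alone, whatever the given coordinate.
\end{lem}

\begin{proof}
Write $d=d_E$ and $d'=d_{E'}$, and let $\lambda,\lambda'$ be local equations of $E,E'$ at $z$. Up to a unit, $\pi=\lambda^d\lambda'^{d'}$. For a function $\varphi$ with $\ord_E\varphi=0$, let $\ord_z\varphi$ be the order at $z$ of its residue on $E$. Let $\gamma$ be as in Proposition \ref{chart}.

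\smallskip
\emph{The multiplicity of $E'$.} Compute $e=\ord_z(\pi\gamma^d)$. We have $e=d'+d\ord_z(\lambda\gamma)$, so $d'\equiv e \bmod d$. By Theorem \ref{bound}, $b-d<d'\le b$. This determines $d'$. Put
\[
\mu=\gcd(d,d'),\qquad r=[k(z):k],\qquad m=\mu r,\qquad c=nNm .
\]
These integers are bounded, since $r\le N$.

\smallskip
\emph{A polynomial of non-zero slope.} For $\varphi\in F^*$ with $\ord_E\varphi=j$, define the slope
\[
\sigma(\varphi)=\ord_z(\varphi^d/\pi^j)=d\ord_z(\gamma^j\varphi)-je .
\]
We look for $h\in K[x]$ of degree at most $m$ with $\sigma(h)\ne0$. Let $W^j$ be the $R$-module of polynomials in $K[x]$ of degree at most $m$ and of order at least $j$ along $E$. By Corollary \ref{depth} and the inequality $\ord_E x\ge0$,
\[
\pi^{c+1}R[x]_{\le m}\subset W^j\subset R[x]_{\le m}\qquad(dc\le j\le dc+d).
\]
These lattices are computed from $R[x]_{\le m}$ by taking successive kernels of the maps ``residue of $\gamma^j\varphi$'' for $j=0,1,\dots$, with coefficients kept reduced modulo $\pi^{c+1}$. The same maps embed $W^j/W^{j+1}$ in $\kappa(E)$. As $W^{dc+d}=\pi W^{dc}$, the quotients with $dc\le j<dc+d$ have total dimension $m+1$ over $k$.

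Choose polynomials representing bases of these quotients. If one of them has non-zero slope, take it for $h$. Otherwise $d$ divides $je$ whenever $W^j\ne W^{j+1}$. Since $\gcd(d,e)=\mu$, at most $\mu$ of the quotients are then non-zero, and one of them has dimension greater than $r$. The images in $\kappa(E)$ of its basis elements all have order $je/d$ at $z$. Their leading coefficients lie in $k(z)$, so they satisfy a non-trivial $k$-linear relation. The corresponding combination $h$ has order $j$ along $E$ and positive slope. In either case we may reduce the coefficients of $h$ modulo $\pi^{c+1}$, so $h$ has bounded size.

\smallskip
\emph{The divisor of $h$ at $z$.} A horizontal prime divisor through $z$ has intersection number at least $(d+d')r$ with the special fibre. So its degree over $K$ is at least $(d+d')r$. By Theorem \ref{bound},
\[
(d+d')r>br\ge n\mu r\ge n\deg h .
\]
Hence no horizontal component of $\dv h$ passes through $z$. Up to a unit at $z$, we thus have $h=\lambda^j\lambda'^{j'}$, where $j=\ord_Eh$ and $j'=\ord_{E'}h$. It follows that
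\[
\sigma:=\sigma(h)=dj'-jd' ,
\]
which determines $j'$. Both $j$ and $j'$ are bounded, by Corollary \ref{depth}.

\smallskip
\emph{The two functions.} Let $\varepsilon=\pm1$ be the sign of $\sigma$, and put
\[
u'=\frac{h^{d'}}{\pi^{j'}},\qquad
w=\Bigl(\frac{h^{d}}{\pi^{j}}\Bigr)^{\varepsilon}+\Bigl(\frac{\pi^{j'}}{h^{d'}}\Bigr)^{\varepsilon}.
\]
They have bounded size. Up to units at $z$, the polynomial $u'$ equals $\lambda^{-\sigma}$, and the two terms of $w$ equal $\lambda'^{|\sigma|}$ and $\lambda^{|\sigma|}$. So $u'$ has order zero and non-constant residue on $E'$, while $w$ is regular at $z$ and non-constant on both $E$ and $E'$. If $u'$ or $w$ has derivative zero, add $\pi x$ to it, which preserves these properties. Then $u'$ is a coordinate for $E'$, and by Lemma \ref{zmt} we have $\cO_{\cX,z}=(B_w)_\fm$ for some maximal ideal $\fm$.

The rest is done by Proposition \ref{chart}. We locate $E$ among the components of $\cX_w$, and find $\fm$ as the centre of the place $z$ of $\kappa(E)$. Exactly one other component of $\cX_w$ passes through $\fm$, and it is $E'$. Exactly one place of $\kappa(E')$ has centre $\fm$, and both places have residue field $B_w/\fm$. Finally we locate $E'$ among the components of $\cX_{u'}$.
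\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Start with the list of components of $\cX_x$, each with the coordinate $x$. For each member $E$ of the list, compute the places at which $x$ is finite and which are not ordinary for its coordinate. By Lemma \ref{ordinary}(i) they are nodes of $\cX$. Apply Lemma \ref{cross} to each of them, and append the resulting component, with its coordinate, if it is not yet in the list. When all members have been treated, repeat the procedure with $1/x$ in place of $x$, using only the places lying over $x=\infty$. (For this we replace $y$ by $y/x^{\deg f}$, which gives an equation of bounded size.) Let $S$ be the set of all components found.

Every member of $S$ is a component of $\cX$. So $|S|\le N$, and Lemma \ref{cross} is applied at most $2N$ times. All coordinates have bounded size, and the data attached to a new component are computed afresh from its coordinate. The total time is therefore polynomial.

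Let $E\in S$, let $z\in E$ be a node which is ordinary for the coordinate used, and let $T$ be as in Lemma \ref{ordinary}(ii). It contains no non-exceptional component, and it meets the rest of the special fibre only at $z$. The procedure does not pass from $E$ through $z$, so $T$ contains no member of $S$. Hence $T$ is a connected component of the union $U$ of the components not in $S$. Conversely, each connected component of $U$ meets a member of $S$, necessarily at an ordinary node, and so is of this form.

Blow down all the connected components of $U$. By Lemma \ref{ordinary}(ii) the result $\cX'$ is an snc model. Its set of components is $S$, and its nodes are exactly those which the procedure has passed through. Its local ring at a node is a localization of the corresponding ring $B_w$. At any other point of $E\in S$ it is a localization of $B_u$, where $u$ is the coordinate used for $E$ at that point.
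\end{proof}

\begin{exmp}
Take $K=\mathbb Q$ and $f=y^2-x^3-p$, for any prime $p$. The special fibre of $\cX_x$ is a cuspidal cubic $E$, and the cusp gives its only finite non-ordinary place. In $\cX$ the neighbour $E'$ of $E$ has multiplicity $b$. In Lemma \ref{cross} one can take $h=x$, and then $\sigma=2$, $u'=x^b/p^2$ and $w=x+p^2/x^b$. Later the procedure reaches the component of multiplicity $6$ in the minimal embedded resolution of the cusp. In the direction of the component of multiplicity $3$ we have $m=3$. There all non-zero polynomials of degree at most $2$ have slope zero, and one can take $h=x^3+p$.
\end{exmp}

\begin{rem}\label{earlier}
In dimension one, desingularization in polynomial time is known for orders in global fields at a given prime (\cite{BuL}, \cite{Ch}) and for plane curves \cite{Ko}. In dimension two, algorithms based on blow-ups are surveyed in \cite{FW}; we know of no polynomial bound for them. Explicit constructions of regular models exist for several classes of curves. Besides elliptic curves, these include curves which are non-degenerate for their Newton polytope \cite{Do}, hyperelliptic curves in odd residue characteristic \cite{Mu}, and cyclic covers of the line of degree prime to $p$ \cite{OS}. See \cite{Li2} for hyperelliptic curves in arbitrary residue characteristic.

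The idea of normalizing models of the line goes back to Jung. The description of components by polynomials in $x$ comes from Mac Lane's key polynomials, as developed by R\"uth \cite{Ru} and used in \cite{FW}, \cite{Mu} and \cite{OS}. The polynomial $h$ of Lemma \ref{cross} plays the part of a key polynomial. We do not require $\cX'$ to be finite over a single model of the line: in each normalization only one or two components are retained.
\end{rem}

\section{Component groups and global models}\label{appl}

Let $L$ be a global field, given as a finite separable extension of $K$. Let $\fp$ be a place of $L$ above $\pi$, with completion $L_\fp$ and residue field $k_\fp$. Let $C$ be a smooth projective geometrically connected curve of positive genus over $L$, given by the equation of a possibly singular plane model. Let $\phi$ be the component group at $\fp$ of the N\'eron model of its Jacobian.

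We recall Raynaud's theorem in the form of \cite{BL}, Theorem 1.1. Let $I$ be the set of geometric components of a regular model of $C$ at $\fp$. Let $\alpha\colon\mathbb Z^I\to\mathbb Z^I$ be the intersection matrix, and let $\beta\colon\mathbb Z^I\to\mathbb Z$ be given by the multiplicities. Then
\begin{equation}\label{raynaud}
\phi(\bar k_\fp)=\ker\beta/\operatorname{im}\alpha
\end{equation}
as Galois modules. The image in $\phi$ of a divisor of degree zero is the class of the vector of intersection numbers of its closure with the members of $I$.

\begin{thm}\label{tamagawa}
Given $L$, $\fp$ and $C$, one can compute in polynomial time:
\begin{itemize}
\item[\rm(i)] the components of the minimal regular model of $C$ at $\fp$, with their multiplicities, genera and intersection numbers;
\item[\rm(ii)] the group $\phi(\bar k_\fp)$ with the action of Frobenius, the group $\phi(k_\fp)$, and the Tamagawa number;
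\item[\rm(iii)] the image in $\phi(k_\fp)$ of any given divisor of degree zero on $C$;
\item[\rm(iv)] the index of $C$ over $L_\fp$.
\end{itemize}
\end{thm}

\begin{proof}
After exchanging the plane coordinates if necessary, $F=L(C)$ is separable over $K(x)$. A scaled primitive element gives an equation $f$ of the form we have been using, and $X$ is $C$ regarded as a curve over $K$. The model $\cX'$ of Theorem \ref{main} is normal, so it is a scheme over the integral closure of $R$ in $L$. Its localization at $\fp$ is a regular model of $C$. Proposition \ref{chart}(ii), applied to elements of $L$, tells us which components lie over $\fp$, what their multiplicities are over $\fp$, and how $k_\fp$ embeds in their function fields.

The geometric components above $E$ correspond to the $k_\fp$-embeddings into $\bar k_\fp$ of the constant field of $\kappa(E)$. The geometric nodes above $z$ correspond to those of $k(z)$, and incidence is given by restriction. These fields have degree at most $N$, although their compositum may be large. To avoid forming it, write each field as the compositum of its maximal subfields of prime power degree, and for each prime $\ell$ embed all the $\ell$-parts in the largest one. In this way we obtain the geometric dual graph with its Frobenius action. The self-intersections follow from (\ref{fibre}), and the genera from (D).

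Castelnuovo's criterion and the effect of a contraction depend only on these numerical data, whence (i). Assertion (ii) follows from (\ref{raynaud}) by Smith normal forms.

For (iii) we need the intersection number with $E$ of the closure of a closed point $P\in X$. Let $B_u$ be one of the rings of Theorem \ref{main}(iii), and suppose $P$ is not a pole of $u$; otherwise the closure does not meet $\Spec B_u$. Let $\mathcal I$ be the ideal sheaf of the closure in $\cX_u$. It is divisorial and has an $R$-flat quotient. So $u_*\mathcal I$ is a vector bundle whose reduction embeds in $\cE_k$. Its splitting numbers are therefore non-negative, with sum at most $a+\deg P$. As in Lemma \ref{split}, the ideal of $P$ in $B_u$ is generated by the elements of $\Lambda_{a+\deg P}$ which vanish at $P$. The local intersection multiplicity at a point of $E$ is the least order there of the residues of these generators. Summing over the points, with their degrees, gives the intersection number with $E$, which is shared equally among its geometric components.

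By \cite{GLL}, Theorem 8.2, the index over $L_\fp$ is the greatest common divisor, over the components $E$, of the multiplicity of $E$ times the index of $E$ over $k_\fp$. As $k_\fp$ is finite, the latter index is the degree of the constant field of $\kappa(E)$. This proves (iv).
\end{proof}

We finish by treating all primes at once.

\begin{thm}\label{global}
{\rm(i)} Given an irreducible polynomial in three variables over a finite field, one can compute in polynomial time a smooth projective surface birational to the surface it defines.

{\rm(ii)} Given a plane equation of a curve over a number field, one can compute a regular projective model over the ring of integers in polynomial time, together with the factorization of one integer of polynomial length.
\end{thm}

The surface is given as the normalization of $\PP^1\times\PP^1$, respectively of $\PP^1_{\mathbb Z}$, in which finitely many fibres are replaced by models as in Theorem \ref{main}.

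\begin{proof}
In case (i), some partial derivative of the polynomial is non-zero. After naming the variables suitably, the function field is thus separable over $\FF_p(t,x)$. So in both cases a primitive element leads to an equation $f\in\cO[x,y]$ of the usual form.

Lemma \ref{generic} presents $A$ as a $K[x]$-algebra by a basis and a multiplication table. Let $D$ be the Jacobian matrix of this presentation, including the derivatives with respect to $t$ in case (i). Its cokernel is the module of differentials of $A$ over the prime field, which is projective, of rank $2$ in case (i) and $1$ in case (ii). So there is a matrix $H$ over $A$ with $DHD=D$. This is a linear system over $K[x]$, and we solve it by (A).

Let $c\in\cO$ be a common denominator of the presentation and of $H$. The same presentation defines a free $\cO[1/c][x]$-algebra $A_1\subset A$. Since $DHD=D$ holds over $A_1$, its module of differentials is projective of the same rank. Hence $A_1$ is smooth over $\FF_p$, respectively over $\mathbb Z[1/c]$.

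Do the same with $1/x$, and enlarge $c$ accordingly. The normalization of $\PP^1_\cO$ in $F$ is then regular, and explicitly known, over $\cO[1/c]$. Factor $c$ and apply Theorem \ref{main} at each prime factor, and in case (i) also at $t=\infty$. The resulting models modify the normalization at finitely many closed points, so they glue to a regular projective surface. In case (i) the factorization takes polynomial time, and a regular surface is smooth.
\end{proof}

\begin{rem}
Some factoring is unavoidable in (ii). For $f=y^2-D$ with $D\in\mathbb Z$, the global functions on a regular model over $\mathbb Z$ form the ring of integers of $\mathbb Q(\sqrt D)$, from which one recovers the largest square dividing $D$; compare \cite{BuL}. The exponents produced by our proofs are large, and we have not tried to reduce them. Theorem \ref{tamagawa} also leaves open the corresponding question for abelian varieties which are not Jacobians.
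\end{rem}

\end{document}
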